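# Lebesgue's measure problem and the ultrafilter theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Boolean prime ideal theorem BPI yields non-measurable sets and the Banach–Tarski paradox. We show that it is nevertheless compatible with a positive solution of Lebesgue's measure problem, and we find the exact consistency strength. From a measurable cardinal we build a model of ZF + DC + BPI in which Lebesgue measure on the line and on the plane extends to a countably additive, isometry-invariant measure on all sets. Conversely, BPI together with such a measure on the line gives an inner model with a measurable cardinal. Invariance under countable groups of translations needs no large cardinal.

## 1. Introduction

A *total measure* on a set $X$ is a countably additive measure defined on all subsets of $X$. Lebesgue's measure problem asks for a translation-invariant total measure on $\mathbb R$ that gives $[0,1]$ measure 1. A Vitali set rules this out, and hence so does a Hamel basis.

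We ask whether the problem can have a positive solution under BPI, the statement that every nontrivial Boolean algebra has an ultrafilter. Over ZF, BPI is equivalent to Tychonoff's theorem for compact Hausdorff spaces, and it implies the Hahn–Banach theorem. DC denotes the axiom of dependent choice.

### Previous results

* Without BPI, a positive solution is consistent with ZF + DC, relative to ZF alone. This is due to Solovay; see [Sa]. From an inaccessible cardinal, all sets of reals can be Lebesgue measurable [So1].
* BPI yields a set that is not Lebesgue measurable [Si], and it yields the Banach–Tarski paradox [Pa]. So under BPI, for $n\ge3$, there is no isometry-invariant total extension of Lebesgue measure on $\mathbb R^n$.
* BPI does not imply choice [HL], even with DC [Pi]. But its standard model, the Cohen–Halpern–Lévy model, contains a Vitali set (Feferman; see [PP]) and a Hamel basis [BSWY]. Kanovei and Schindler [KS] obtain a $\Delta^1_3$ Hamel basis in a variant of that model.
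* The preprint [M1] proves that ZF + DC + "there is no Vitali set" is consistent with a large fragment of BPI. The same statement for full BPI is the subject of [M2]. We regard that statement as known and claim no priority for it.

Excluding Vitali sets removes one obstruction, but it does not produce a measure. To our knowledge, no model of BPI was known in which Lebesgue measure has a total extension invariant even under $\mathbb Q$.

### New results

**Theorem A.** *The following theories are equiconsistent.*

1. *ZFC + "there is a measurable cardinal".*
2. *ZF + DC + BPI + "for $n=1,2$, Lebesgue measure on $\mathbb R^n$ extends to an isometry-invariant total measure".*
3. *ZF + BPI + "there is a translation-invariant total measure on $\mathbb R$ giving $[0,1]$ measure 1".*

*More precisely, under (1) some symmetric extension satisfies (2), and (3) proves that there is an inner model of (1).*

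The range of dimensions in (2) is optimal by [Pa]. The lower bound comes from the following substitute for Vitali's argument.

**Theorem B** (ZF + BPI). *The group $\mathbb T=\mathbb R/\mathbb Z$ is the union of a well-ordered family of subgroups of infinite index.*

For countable groups no large cardinal is needed.

**Theorem C.** *Every model of ZFC has a symmetric extension satisfying ZF + DC + BPI in which, for every countable subgroup $D\le\mathbb R$, Lebesgue measure extends to a $D$-invariant total measure on $\mathbb R$.*

In particular, that model has no Vitali set and no Hamel basis. If it is built over $L$, it has no inner model with a measurable cardinal, so by Theorem A the measure problem has no solution in it. Under BPI, therefore, a solution of the measure problem is strictly stronger than the absence of Vitali sets.

### Method and credits

We force with a measure algebra. Using amenability, we enlarge the algebra until it carries an equivariant "random ultrafilter", and this gives BPI. The measure of a set is then the conditional probability that a fresh random point belongs to it.

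Defining measures by random points, and using a $\kappa$-complete ultrafilter inside a random extension, are ideas of Solovay [Sa, So2]. Dynamical criteria for BPI go back to Blass; see [Bl] and [Ra]. Our criterion is a Boolean analogue of equivariant injectivity in the sense of Hamana [Ha]. We use standard facts about forcing and symmetric extensions from [Je], and about measure algebras from [Fr].

## 2. The lower bound

In this section we work in ZF + BPI.

### Proof of Theorem B

**Step 1: an independent family.** Enumerate $2^{<\omega}$ without repetition as $s_1,s_2,\dots$. For $y\in2^\omega$ put
$$p_y=\sum_{k:\ s_k\subset y}2^{-k!}\pmod 1 .$$
A nontrivial integer combination of these series, taken over distinct $y$, has the form $\sum_k c_k2^{-k!}$. Here the $c_k$ are bounded integers and infinitely many are nonzero. For large $j$, the number $2^{j!}\sum_{k>j}c_k2^{-k!}$ is nonzero and has absolute value less than 1. So the combination is not an integer. Hence the $p_y$ freely generate a free abelian subgroup of $\mathbb T$.

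**Step 2: many characters.** Fix $\tau\in\mathbb T$ of infinite order. We claim that there is a single function $\chi:\mathcal P(2^\omega)\times\mathbb T\to\mathbb T$ such that each $\chi_A=\chi(A,\cdot)$ is a homomorphism and
$$\chi_A(p_y)=\begin{cases}\tau&\text{if }y\in A,\\0&\text{if }y\notin A.\end{cases}$$

These requirements form a family of equations. Each defines a closed subset of $\mathbb T^{\mathcal P(2^\omega)\times\mathbb T}$, which is compact by BPI. Finitely many equations mention only finitely many sets $A$ and finitely many points of $\mathbb T$.

For each of these $A$, Step 1 lets us define $\chi_A$ on the group generated by the relevant $p_y$. Since $\mathbb T$ is divisible, we can extend it to the remaining points one generator at a time. So the closed sets have the finite intersection property, and $\chi$ exists.

If $A\ne B$, then $\chi_A-\chi_B$ takes one of the values $\pm\tau$. Its kernel therefore has infinite index.

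**Step 3: a long sequence of sets of reals.** For $t\in2^\omega$, let $\mathrm{OD}_{\chi,t}$ be the class of sets definable from $\chi$, $t$ and ordinals. It has a well-ordering that is uniformly definable from $\chi$ and $t$.

Let $\theta$ be the least nonzero ordinal such that no $\mathrm{OD}_{\chi,t}$ contains a surjection $2^\omega\to\theta$. It exists because the ordinals onto which $2^\omega$ can be mapped form a set. It is a limit ordinal, since a surjection onto $\alpha$ definably gives one onto $\alpha+1$.

Write $t\oplus y$ for the interleaving of $t$ and $y$. For $\alpha<\theta$, define $e_\alpha:2^\omega\to\alpha+1$ by $e_\alpha(t\oplus y)=f(y)$, where $f$ is the least surjection $2^\omega\to\alpha+1$ in $\mathrm{OD}_{\chi,t}$. If there is no such $f$, let the value be 0. Then $e_\alpha$ is onto. Put
$$A_\alpha=\{y\oplus z: e_\alpha(y)\le e_\alpha(z)\}.$$
This set codes a prewellordering of length $\alpha+1$, so the $A_\alpha$ are pairwise distinct. The sequence $\langle A_\alpha:\alpha<\theta\rangle$ is definable from $\chi$.

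**Step 4: the cover.** Let $x\in\mathbb T$, and let $t$ be a binary expansion of $x$. The map $\alpha\mapsto\chi_{A_\alpha}(x)$ lies in $\mathrm{OD}_{\chi,t}$.

Suppose this map were injective. Its inverse, extended by 0, would map $\mathbb T$ onto $\theta$. Composing with the usual surjection $2^\omega\to\mathbb T$ would contradict the definition of $\theta$. Therefore
$$\mathbb T=\bigcup_{\alpha<\beta<\theta}\ker(\chi_{A_\alpha}-\chi_{A_\beta}).$$
By Step 2 all these subgroups have infinite index. ∎

### Proof that (3) gives an inner model of (1)

The measure in (3) vanishes on points. So it induces a translation-invariant total probability measure $m$ on $\mathbb T$. Write $\mathbb T=\bigcup_{\xi<\delta}J_\xi$ as in Theorem B. Each $J_\xi$ has arbitrarily many disjoint translates, so $m(J_\xi)=0$.

Push $m$ forward by the map $x\mapsto\min\{\xi:x\in J_\xi\}$. This gives a total probability measure $\nu$ on the ordinal $\delta$ that vanishes on points. Let
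$$P=\{(Y,q):Y\subseteq\delta,\ q\in\mathbb Q,\ \nu(Y)>q\}.$$
The inner model $L[P]$ satisfies ZFC and contains the restriction of $\nu$ to $\mathcal P(\delta)\cap L[P]$. In $L[P]$, this restriction is a total probability measure vanishing on points.

In ZFC, the least cardinal carrying such a measure is real-valued measurable (Ulam; see [Je, Chapter 10]). Every real-valued measurable cardinal is measurable in an inner model (Solovay [So2]). ∎

## 3. Two criteria for symmetric extensions

From now on the ground model $V$ satisfies ZFC.

### Conventions

A *probability algebra* is a complete Boolean algebra with a strictly positive, countably additive probability measure, always denoted $\mu$. We use the following standard facts.

* Probability algebras are ccc.
* A measure-preserving homomorphism between probability algebras is injective and preserves all suprema. All inclusions of probability algebras below preserve measure.
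* The metric completion of the union of a chain of probability algebras is a probability algebra. If the chain has uncountable cofinality, the union is already complete.

A *$G$-probability algebra* is a probability algebra with a measure-preserving action of a group $G$. Let $\mathcal F$ be a filter of subgroups of $G$ closed under conjugation. An object on which $G$ acts is *symmetric* if its stabilizer lies in $\mathcal F$.

We call $(\mathbb B,G,\mathcal F)$ a **random system** if $\mathbb B$ is a $G$-probability algebra, $\mathcal F$ is closed under countable intersections, and every element of $\mathbb B$ is symmetric.

Fix a random system and a $V$-generic filter $K\subseteq\mathbb B$. Names are sets of pairs $(\dot y,b)$ with $b\in\mathbb B$, and $\operatorname{op}(\dot x,\dot y)$ is the canonical name for an ordered pair. Let HS be the class of hereditarily symmetric names. The symmetric extension
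$$N=\{\dot x^K:\dot x\in\mathrm{HS}\}$$
is a model of ZF. Boolean values always refer to the full extension $V[K]$. For all names we have $g[\![\varphi(\dot x)]\!]=[\![\varphi(g\dot x)]\!]$.

Polish spaces of $V$ are reinterpreted in $V[K]$. We use the usual correspondence between names and random variables. Suppose a subalgebra of $\mathbb B$ is the measure algebra of a probability space $\Omega$, and $X$ is Polish.

* A measurable map $F:\Omega\to X$ gives a name $\dot x$ with $[\![\dot x\in E]\!]=[F^{-1}E]$ for Borel $E$.
* Every name for a point of $X$ whose values $[\![\dot x\in E]\!]$ lie in this subalgebra arises in this way, up to forced equality.
* The correspondence commutes with Borel operations coded in $V$.
* If $g$ acts by a bijection of $\Omega$, then $g\dot x$ corresponds to $F\circ g^{-1}$.

In particular, $f\in L^\infty(\mathbb B)$ gives a real $f^K$. For rational $q$ we have $f^K>q$ if and only if $[f>q]\in K$.

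**Lemma 3.1.** *$N$ is closed under $\omega$-sequences in $V[K]$. Hence $N$ satisfies DC, and it has the same reals, Borel sets and Borel maps as $V[K]$.*

*Proof.* Let $\dot f^K:\omega\to N$. For each $n$, consider the conditions $p$ that force $\dot f(n)=\dot s$ for some $\dot s\in\mathrm{HS}$. Choose a maximal antichain $I_n$ among them, with witnesses $\dot s_{n,p}$ for $p\in I_n$. Each $I_n$ is countable and meets $K$. So
$$\{(\operatorname{op}(\check n,\dot s_{n,p}),p):n<\omega,\ p\in I_n\}$$
names $\dot f^K$. It is fixed by the intersection of the stabilizers of the countably many $p$ and $\dot s_{n,p}$, so it lies in HS. ∎

### A criterion for BPI

For a nonempty $G$-set $Z$, let $\operatorname{Map}(Z,\mathbb B)$ be the Boolean algebra of all functions $Z\to\mathbb B$. The group acts on it by
$$(g\varphi)(z)=g\bigl(\varphi(g^{-1}z)\bigr).$$
We identify $\mathbb B$ with the constant functions, and write $\sup\varphi=\bigvee_z\varphi(z)$. The group $G$ acts on itself by left multiplication.

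Let $D\subseteq\operatorname{Map}(Z,\mathbb B)$ be a $G$-invariant subalgebra containing $\mathbb B$. A **retraction** on $D$ is a $G$-equivariant Boolean homomorphism $u:D\to\mathbb B$ that is the identity on $\mathbb B$. Since $\varphi$ lies below the constant $\sup\varphi$, every retraction satisfies
$$u(\varphi)\le\sup\varphi. \tag{$*$}$$

**Lemma 3.2.** *If there is a retraction $u$ on the algebra of symmetric elements of $\operatorname{Map}(G,\mathbb B)$, then $N\models\mathrm{BPI}$.*

*Proof.* Let $B\in N$ be a nontrivial Boolean algebra. Take HS names $\dot B$ and $\dot\le$ for its underlying set and its order, and let $H\in\mathcal F$ fix both. Let $S$ be the set of names that occur as first coordinates in $\dot B$. It is an $H$-invariant subset of HS.

By the maximum principle, there is a name $\dot W$ that is forced to be an ultrafilter on $(\dot B,\dot\le)$ whenever the latter is a nontrivial Boolean algebra. It need not be symmetric. Each $h\dot W$ with $h\in H$ has the same property.

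Using representatives of the right cosets of $H$, choose $\rho:G\to H$ with $\rho(hg)=h\rho(g)$ for all $h\in H$. For $\dot a\in S$ put
$$\varphi_{\dot a}(g)=[\![\dot a\in\rho(g)\dot W]\!].$$
For $h\in H$ we have
$$(h\varphi_{\dot a})(g)=h[\![\dot a\in h^{-1}\rho(g)\dot W]\!]=\varphi_{h\dot a}(g).$$
Thus each $\varphi_{\dot a}$ is symmetric, and the name
$$\dot U=\{(\dot a,u(\varphi_{\dot a})):\dot a\in S\}$$
is fixed by $H$. So $U=\dot U^K$ lies in $N$.

Let $F\subseteq S$ be finite. For each $\dot a\in F$, select whichever of $\varphi_{\dot a}$ and $\neg\varphi_{\dot a}$ is sent into $K$ by $u$. Let $\psi$ be the meet of the selected functions. Then $u(\psi)\in K$. By $(*)$ and genericity, $\psi(g)\in K$ for some $g$. The ultrafilter $W=(\rho(g)\dot W)^K$ on $B$ then satisfies
$$u(\varphi_{\dot a})\in K\iff\dot a^K\in W\qquad(\dot a\in F).$$

Taking $|F|\le2$ shows that $U\subseteq B$ and that the left side depends only on $\dot a^K$. Taking arbitrary $F$ shows that on every finite subset of $B$, the set $U$ agrees with some ultrafilter. Hence $U$ is an ultrafilter. ∎

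### A criterion for total measures

**Lemma 3.3.** *Let $X$ be a Polish space in $V$, and let $\dot x_i$ $(i\in I)$ be names for points of $X$. Fix a countably complete proper filter on $I$, to which "almost all" refers. Assume:*

* **(S1)** *For each $g\in G$, we have $\Vdash g\dot x_i=\dot x_i$ for almost all $i$.*
* **(S2)** *For each $\dot A\in\mathrm{HS}$, there is a real $r$ with $\mu[\![\dot x_i\in\dot A]\!]=r$ for almost all $i$.*

*Then $N$ has a total probability measure $m$ on $X$ with the following property. Suppose that $\dot t$ is a name for a Borel map $X\to X$ and that*

* **(S3)** *for each $H\in\mathcal F$, for almost all $i$, there is $g\in H$ with $\Vdash g\dot x_i=\dot t(\dot x_i)$.*

*Then $t=\dot t^K$ preserves $m$.*

*Proof.* Let $\dot A\in\mathrm{HS}$ and $c\in\mathbb B$. The name $\{(\dot y,b\wedge c):(\dot y,b)\in\dot A\}$ lies in HS. So by (S2), $\mu(c\wedge[\![\dot x_i\in\dot A]\!])$ takes a single value for almost all $i$.

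As a function of $c$, this value is finitely additive and bounded by $\mu(c)$. It is therefore countably additive. By the Radon–Nikodym theorem, there is a unique $f_{\dot A}\in L^\infty(\mathbb B)$ with $0\le f_{\dot A}\le1$ such that, for each $c$,
$$\int_c f_{\dot A}\,d\mu=\mu\bigl(c\wedge[\![\dot x_i\in\dot A]\!]\bigr)\quad\text{for almost all }i. \tag{1}$$
For $A=\dot A^K\subseteq X$, define $m(A)=(f_{\dot A})^K$.

*The definition is unambiguous.* If $b\Vdash\dot A=\dot B$, then (1), applied to all $c\le b$, gives $f_{\dot A}=f_{\dot B}$ on $b$. In the same way $m(X)=1$ and $m(\emptyset)=0$.

*The function $m$ belongs to $N$.* By (S1) and (1),
$$\int_{gc}f_{g\dot A}\,d\mu=\int_c f_{\dot A}\,d\mu .$$
Hence $f_{g\dot A}=gf_{\dot A}$. Choose a $G$-invariant set $S\subseteq\mathrm{HS}$ in $V$ that contains names for all points of $X$ and all subsets of $X$ in $N$. The name
$$\{(\operatorname{op}(\dot A,\check q),[f_{\dot A}>q]):\dot A\in S,\ q\in\mathbb Q\}$$
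is fixed by $G$. On subsets of $X$, its value is the relation $m(A)>q$. So $m\in N$.

*Countable additivity.* Let $\dot s\in\mathrm{HS}$ name a sequence of disjoint sets $A_n\subseteq X$. In $V$, form the HS names
$$\dot A_n=\{(\dot y,[\![\dot y\in\dot s(n)]\!]):\dot y\in S\}.$$
Then $\dot A_n^K=A_n$. Take an HS name $\dot A$ for the union, and take $b\in K$ forcing that $\dot A$ is the disjoint union of the $\dot A_n$.

Fix $c\le b$. By countable completeness, a single $i$ satisfies (1) for $\dot A$ and for every $\dot A_n$. Since $\mu$ is countably additive,
$$\int_c f_{\dot A}\,d\mu=\sum_n\int_c f_{\dot A_n}\,d\mu .$$
Thus $f_{\dot A}=\sum_n f_{\dot A_n}$ on $b$. Consequently $m(\bigcup_nA_n)=\sum_nm(A_n)$.

*Invariance.* Let $\dot t$ satisfy (S3). By Lemma 3.1, $t\in N$. Given $A\subseteq X$ in $N$, take HS names $\dot A$ and $\dot B$ for $A$ and $t^{-1}[A]$. Take $b\in K$ forcing $\dot B=\dot t^{-1}[\dot A]$.

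Fix $c\le b$, and let $H\in\mathcal F$ fix $c$ and $\dot A$. For almost all $i$, the element $g\in H$ given by (S3) satisfies
$$g\bigl(c\wedge[\![\dot x_i\in\dot A]\!]\bigr)=c\wedge[\![\dot t(\dot x_i)\in\dot A]\!]=c\wedge[\![\dot x_i\in\dot B]\!].$$
Since $g$ preserves $\mu$, equation (1) gives $f_{\dot A}=f_{\dot B}$ on $b$. So $m(t^{-1}[A])=m(A)$. ∎

## 4. Constructing retractions

Amenability always refers to the discrete topology. An amenable group that acts by continuous affine maps on a nonempty compact convex subset of a locally convex space has a fixed point. Solvable groups and locally finite groups are amenable. Amenability is preserved by group extensions and by directed unions.

Let $\mathbb A$ be a $G$-probability algebra and $Z$ a nonempty $G$-set. A **partial retraction for $Z$ over $\mathbb A$** is an equivariant homomorphism $u:D\to\mathbb A$ satisfying $(*)$, where $D$ is a $G$-invariant subalgebra of $\operatorname{Map}(Z,\mathbb A)$. We note four facts.

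* There is a trivial partial retraction, with domain $\{0,1\}$.
* A partial retraction over $\mathbb A$ remains one over every larger $G$-probability algebra, because suprema are preserved.
* The union of a chain of partial retractions is a partial retraction.
* A partial retraction fixes each constant $a$ in its domain, by $(*)$ applied to $a$ and $\neg a$.

**Lemma 4.1.** *Let $G$ be amenable. For $j\in J$, let $u_j:D_j\to\mathbb A$ be a partial retraction for $Z_j$ over $\mathbb A$. Then there is a $G$-probability algebra $\mathbb A'\supseteq\mathbb A$ over which each $u_j$ extends to a partial retraction with domain $\operatorname{Map}(Z_j,\mathbb A)$.*

*If $\kappa$ is inaccessible and $\mathbb A$, $J$ and all the $Z_j$ have size less than $\kappa$, then $\mathbb A'$ can be taken of size less than $\kappa$.*

*Proof.* Put $C_j=\operatorname{Map}(Z_j,\mathbb A)$, and write St for the Stone space. Let $Y$ be the set of all
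$$(w,(y_j)_{j\in J})\in\operatorname{St}(\mathbb A)\times\prod_j\operatorname{St}(C_j)$$
such that, for all $j\in J$, $a\in\mathbb A$ and $\varphi\in D_j$,
$$a\in y_j\iff a\in w,\qquad\qquad\varphi\in y_j\iff u_j(\varphi)\in w. \tag{2}$$
The set $Y$ is compact and $G$-invariant.

The projection $Y\to\operatorname{St}(\mathbb A)$ is onto. To see this, fix $w$ and $j$. If $a\in w$ and $u_j(\varphi)\in w$, then $(*)$ gives $a\wedge\sup\varphi\ne0$. So $a\wedge\varphi\ne0$ in $C_j$. The elements $a\wedge\varphi$ of this kind are closed under meets, so some ultrafilter $y_j$ contains all of them. This ultrafilter satisfies (2).

Consider the Radon probability measures $\nu$ on $Y$ such that
$$\nu\{a\in w\}=\mu(a)\qquad\text{for all }a\in\mathbb A .$$
Such measures exist: the state that $\mu$ defines on $C(\operatorname{St}\mathbb A)\subseteq C(Y)$ extends to a state on $C(Y)$. They form a weak-\* compact, convex, $G$-invariant set. By amenability, this set contains a $G$-invariant measure $\nu$.

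Let $\mathbb A'$ be the measure algebra of $(Y,\nu)$. Embed $\mathbb A$ in it by $a\mapsto[\{a\in w\}]$, and put
$$u_j'(\varphi)=[\{\varphi\in y_j\}]\qquad(\varphi\in C_j).$$
These maps are equivariant homomorphisms. By (2), $u'_j$ extends $u_j$ and is the identity on $\mathbb A$. The latter property gives $(*)$. The size bound is clear from the construction. ∎

## 5. The model from a measurable cardinal

**Theorem 5.1.** *Let $\kappa$ be measurable. Let $\Gamma$ be a solvable Polish group that acts continuously on a Polish space $X$ and preserves a Borel probability measure $\nu$. Then some symmetric extension $N$ satisfies ZF + DC + BPI and has a total probability measure on $X$ that is invariant under all of $\Gamma$, as interpreted in $N$.*

Adding retractions adds new elements of $\Gamma$. Invariance under these requires new symmetries, and new symmetries require new retractions. We therefore build the group and the algebra together.

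### The construction

For $\beta<\kappa$ we define an amenable group $G_\beta$ and a $G_\beta$-probability algebra $\mathbb B_\beta$. Both have size less than $\kappa$, and both increase with $\beta$. For $\alpha\le\beta$ we maintain the following.

* **(a)** There is a homomorphism $\pi_\alpha:G_\beta\to G_\alpha$ that is the identity on $G_\alpha$. These maps agree for different $\beta$, and $\pi_\alpha\pi_\beta=\pi_\alpha$.
* **(b)** $G_\beta$ acts on $\mathbb B_\alpha$ through $\pi_\alpha$.
* **(c)** There is a partial retraction $u_{\alpha,\beta}$ over $\mathbb B_\beta$ for the $G_\beta$-set $G_\alpha$, where $g\cdot z=\pi_\alpha(g)z$. These partial retractions increase with $\beta$.

By (a) and (b), every later group acts on $\operatorname{Map}(G_\alpha,\mathbb B_\beta)$ through $\pi_\beta$. So $u_{\alpha,\beta}$ remains a partial retraction at all later stages.

Start with the trivial group and $\mathbb B_0=\{0,1\}$. Each $u_{\beta,\beta}$ is the trivial partial retraction. At limit stages take unions, and complete the algebra metrically. The action extends to the completion.

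At a successor stage, let $\Omega_\beta=\operatorname{St}(\mathbb B_\beta)$, with its Baire $\sigma$-algebra and the measure induced by $\mu$. Its measure algebra is $\mathbb B_\beta$, and $G_\beta$ acts on it by measure-preserving homeomorphisms.

Let $L_\beta$ be the group of measurable maps $\Omega_\beta\to\Gamma$ under pointwise multiplication. It is solvable because $\Gamma$ is. The group $G_\beta$ acts on it by $\ell\mapsto\ell\circ g^{-1}$. Put
$$G_{\beta+1}=L_\beta\rtimes G_\beta ,$$
and let $\pi_\beta$ be the projection with kernel $L_\beta$. This group is amenable. It acts on $\Omega_\beta\times X$ by
$$g(w,x)=(gw,x),\qquad\ell(w,x)=(w,\ell(w)x)\qquad(g\in G_\beta,\ \ell\in L_\beta). \tag{3}$$
By Fubini's theorem the action preserves $\mu\times\nu$.

Let $\mathbb A_\beta\supseteq\mathbb B_\beta$ be the measure algebra of this product. Then $G_{\beta+1}$ acts on $\mathbb B_\beta$ through $\pi_\beta$. Apply Lemma 4.1 to $G_{\beta+1}$, $\mathbb A_\beta$ and the family $(u_{\alpha,\beta})_{\alpha\le\beta}$. This gives $\mathbb B_{\beta+1}$ and partial retractions $u_{\alpha,\beta+1}$ with domains $\operatorname{Map}(G_\alpha,\mathbb A_\beta)$. Since $\kappa$ is inaccessible, all sizes stay below $\kappa$.

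Finally put
$$G=\bigcup_{\beta<\kappa}G_\beta,\qquad\mathbb B=\bigcup_{\beta<\kappa}\mathbb B_\beta,\qquad H_\alpha=\ker(\pi_\alpha:G\to G_\alpha).$$
The $H_\alpha$ form a decreasing sequence of normal subgroups, and $H_\alpha$ fixes $\mathbb B_\alpha$ pointwise. Let $\mathcal F$ be the filter they generate. Then $(\mathbb B,G,\mathcal F)$ is a random system. By Lemma 3.1, its symmetric extension $N$ satisfies ZF + DC.

Since $|G_\alpha|<\kappa$, every function $G_\alpha\to\mathbb B$ takes its values in some $\mathbb B_\beta$. Hence $u_\alpha=\bigcup_\beta u_{\alpha,\beta}$ is a $G$-equivariant retraction
$$u_\alpha:\operatorname{Map}(G_\alpha,\mathbb B)\to\mathbb B .$$

### BPI holds in $N$

We use two theorems of Sikorski [Ko, §5].

* Let $f_1,f_2$ be homomorphisms from two subalgebras of a Boolean algebra into a common target. Suppose that $a_1\wedge a_2=0$ always implies $f_1(a_1)\wedge f_2(a_2)=0$. Then they have a unique common extension to the subalgebra generated by their domains.
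* A homomorphism from a subalgebra into a complete Boolean algebra extends to the whole algebra.

Let $D_\alpha\subseteq\operatorname{Map}(G,\mathbb B)$ and $\mathbb F_\alpha\subseteq\mathbb B$ be the subalgebras of elements fixed by $H_\alpha$. Since $H_\alpha$ is normal, both are $G$-invariant, and $G$ acts on both through $\pi_\alpha$. The algebra $\mathbb F_\alpha$ is complete. If $\varphi\in D_\alpha$, then $\sup\varphi\in\mathbb F_\alpha$.

We recursively define an increasing sequence of equivariant homomorphisms $r_\alpha:D_\alpha\to\mathbb F_\alpha$, where $r_\alpha$ is the identity on $\mathbb F_\alpha$.

Let $r=\bigcup_{\beta<\alpha}r_\beta$, or let $r$ be the identity on $\{0,1\}$ if $\alpha=0$. Then $r$ satisfies $(*)$. Suppose $\varphi\in\operatorname{dom}r$, $a\in\mathbb F_\alpha$ and $\varphi\wedge a=0$. Then
$$r(\varphi)\wedge a\le(\sup\varphi)\wedge a=0 .$$
So $r$ and the identity on $\mathbb F_\alpha$ have a common extension to the subalgebra $E\subseteq D_\alpha$ generated by their domains. This extension is equivariant, because it is equivariant on generators.

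Extend it further to a homomorphism $s:D_\alpha\to\mathbb F_\alpha$, which need not be equivariant. For $\varphi\in D_\alpha$ put
$$\Phi_\varphi(z)=z\,s(z^{-1}\varphi)\quad(z\in G_\alpha),\qquad r_\alpha(\varphi)=u_\alpha(\Phi_\varphi).$$
The map $\varphi\mapsto\Phi_\varphi$ is a homomorphism, and $\Phi_{g\varphi}=g\Phi_\varphi$ for all $g\in G$. So $r_\alpha$ is an equivariant homomorphism. In particular, its values are fixed by $H_\alpha$.

For $\varphi\in E$, the function $\Phi_\varphi$ is constant with value $s(\varphi)$. Hence $r_\alpha$ extends both $r$ and the identity on $\mathbb F_\alpha$. This completes the recursion.

The symmetric elements of $\operatorname{Map}(G,\mathbb B)$ are exactly those of $\bigcup_\alpha D_\alpha$, and $\mathbb B=\bigcup_\alpha\mathbb F_\alpha$. So $\bigcup_\alpha r_\alpha$ is a retraction as in Lemma 3.2, and $N\models\mathrm{BPI}$.

### The invariant measure

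Let $\dot x_\beta$ be the name given by the projection $\Omega_\beta\times X\to X$. We apply Lemma 3.3 with a nonprincipal $\kappa$-complete ultrafilter on $I=\kappa$.

**(S1).** Every $g\in G$ lies in $G_\beta$ for all large $\beta$. For such $\beta$, formula (3) gives $\Vdash g\dot x_\beta=\dot x_\beta$.

**(S2).** Every function $\kappa\to[0,1]$ is constant on a set in the ultrafilter. This is the only place where we need more than the inaccessibility of $\kappa$.

**(S3).** Let $\dot t$ be any name for an element of $\Gamma$, and fix $\alpha<\kappa$. The name $\dot t$ is determined by countably many Boolean values. So for all large $\beta\ge\alpha$, it corresponds to a measurable map $\tau:\Omega_\beta\to\Gamma$.

Let $\ell$ be the pointwise inverse of $\tau$. Then $\ell\in L_\beta\subseteq H_\alpha$. By (3), the name $\ell\dot x_\beta$ corresponds to the map $(w,x)\mapsto\tau(w)x$. Thus $\Vdash\ell\dot x_\beta=\dot t\cdot\dot x_\beta$.

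Lemma 3.3 now gives a total probability measure on $X$ in $N$ that is invariant under every element of $\Gamma^N$. This proves Theorem 5.1. ∎

### Completion of the proof of Theorem A

Let $\Gamma=\mathbb R^2\rtimes O(2)$ be the isometry group of the plane. It is solvable and unimodular. The integer translations form a discrete cocompact subgroup, so $X=\Gamma/\mathbb Z^2$ carries a $\Gamma$-invariant Borel probability measure. Take $N$ and $m$ from Theorem 5.1, and work in $N$.

A coset $x=\gamma\mathbb Z^2$ determines the unit square grid $\Lambda_x=\gamma[\mathbb Z^2]\subseteq\mathbb R^2$. We have $\Lambda_{\gamma'x}=\gamma'[\Lambda_x]$ for all $\gamma'\in\Gamma$. For arbitrary $A\subseteq\mathbb R^2$ define
$$m_2(A)=\int_X|A\cap\Lambda_x|\,dm(x).$$
By monotone convergence, $m_2$ is a total measure. It is isometry-invariant, nonzero, and finite on bounded sets. So we may normalize it to have $m_2([0,1)^2)=1$.

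By the uniqueness of Haar measure, $m_2$ agrees with Lebesgue measure on Borel sets. By monotonicity, it agrees with it on all Lebesgue measurable sets. Finally,
$$m_1(A)=m_2(A\times[0,1))$$
is an isometry-invariant total extension of Lebesgue measure on $\mathbb R$.

Thus (1) yields a symmetric extension satisfying (2). Clearly (2) implies (3). By Section 2, (3) yields an inner model of (1). ∎

## 6. Countable groups

### Proof of Theorem C

Let $\Lambda\le2^\omega$ be the group of finitely supported sequences. Let $G$ be the group of transformations of $(2^\omega)^{\omega_1}$ generated by the following two kinds of maps:

* adding an element of $\Lambda$ to one coordinate;
* transposing two coordinates.

This group is locally finite and has size $\aleph_1$. It acts on the measure algebra $\mathbb A_0$ of the product measure.

Apply Lemma 4.1 repeatedly with $Z=G$, for $\omega_2$ steps. At limit stages take unions and complete the algebra. Let $\mathbb A$ be the union of this chain. Every function $G\to\mathbb A$ appears at some stage, so we obtain a retraction $u:\operatorname{Map}(G,\mathbb A)\to\mathbb A$.

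For $\alpha<\omega_1$, let $H_\alpha$ consist of the elements of $G$ that neither move nor alter any coordinate below $\alpha$. These subgroups generate a countably complete filter $\mathcal F$. It is closed under conjugation, because each $g\in G$ commutes with $H_\alpha$ for all large $\alpha$.

Let $\mathbb B$ be the algebra of symmetric elements of $\mathbb A$. It is $G$-invariant, contains $\mathbb A_0$, and is closed under countable suprema. So $(\mathbb B,G,\mathcal F)$ is a random system. By equivariance, $u$ sends the symmetric elements of $\operatorname{Map}(G,\mathbb B)$ into $\mathbb B$. Lemmas 3.1 and 3.2 show that $N$ satisfies ZF + DC + BPI.

Apply Lemma 3.3 to the coordinate names $\dot x_i$ $(i<\omega_1)$ and the co-countable filter.

* (S1) holds because each $g\in G$ affects only finitely many coordinates.
* (S2) holds because, if $H_\alpha$ fixes $\dot A$ and $i,j\ge\alpha$, then the transposition of $i$ and $j$ sends $[\![\dot x_i\in\dot A]\!]$ to $[\![\dot x_j\in\dot A]\!]$.
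* (S3) holds for translation by any $\lambda\in\Lambda$, because adding $\lambda$ to a coordinate $i\ge\alpha$ is an element of $H_\alpha$.

So $N$ has a $\Lambda$-invariant total probability measure $m$ on $2^\omega$. By invariance, $m$ agrees with the coin-tossing measure on cylinders, and hence on Borel sets.

Now let $D\le\mathbb R$ be a countable subgroup in $N$. We may assume $\mathbb Q\subseteq D$, so that $D/\mathbb Z$ acts ergodically on $\mathbb T$.

By the theorems of Dye [Dy] and Ornstein–Weiss [OW], any two ergodic measure-preserving actions of countable amenable groups on standard atomless probability spaces are orbit equivalent. So in $V[K]$ there are invariant conull Borel sets $X_0\subseteq2^\omega$ and $T_0\subseteq\mathbb T$, and a measure-preserving Borel bijection $F:X_0\to T_0$ that carries $\Lambda$-orbits onto $D$-orbits. By Lemma 3.1, $F\in N$.

In $N$, put $m'(A)=m(F^{-1}[A])$ for $A\subseteq\mathbb T$. This is a total extension of Haar measure. Fix $d\in D$. The sets
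$$X_\lambda^d=\{x\in X_0:F(x+\lambda)=F(x)+d\}\qquad(\lambda\in\Lambda)$$
partition $X_0$, and so do their translates $X_\lambda^d+\lambda$. Hence
$$m'(A+d)=\sum_{\lambda\in\Lambda}m\bigl((F^{-1}[A]\cap X_\lambda^d)+\lambda\bigr)=m'(A).$$
Therefore
$$A\mapsto\int_{\mathbb T}|A\cap(t+\mathbb Z)|\,dm'(t)$$
is a $D$-invariant total extension of Lebesgue measure on $\mathbb R$. ∎

The same model satisfies both the Hahn–Banach theorem and the following automatic continuity principle. For separable spaces, the principle also follows from the absence of Vitali sets [LZ].

**Corollary 6.1.** *In the model of Theorem C, every additive map from a Banach space to a normed space is continuous.*

*Proof.* Suppose $f$ is additive and discontinuous. Then $f$ is unbounded on every ball around 0. By DC, choose $v_n$ with $\|v_n\|\le2^{-n}$ and $\|f(v_n)\|\ge n$.

Let $m$ be the $\Lambda$-invariant total measure on $2^\omega$ constructed above. By countable additivity, there is $k$ such that
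$$A=\Bigl\{x\in2^\omega:\bigl\|f\bigl(\textstyle\sum_nx(n)v_n\bigr)\bigr\|\le k\Bigr\}$$
has measure greater than $1/2$. For each $n$, the set $A$ then meets its image under flipping bit $n$. Hence $\|f(v_n)\|\le2k$ for all $n$, a contradiction. ∎
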